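\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\segment}[2]{\subsection{#2}\label{#1}}
\newtheorem*{theorem}{Theorem}
\newtheorem*{proposition}{Proposition}
\newtheorem*{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Uu}{\mathcal{U}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\nN}{\mathfrak{n}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\Mot}{\mathbf{Mot}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ad}{\operatorname{ad}}

\begin{document}

\title{Mixed Tate motives and Galois orbits of paths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
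We prove that the motivic iterated integrals on a single punctured line of good reduction span the Hopf algebra of mixed Tate motives, in all weights, in two new situations. The first is the ring $\ZZ[\zeta_8,1/30]$; this accounts for all mixed Tate motives over $\QQ$ unramified outside $2$, $3$ and $5$. The second is the infinite tower of ray class fields of $\QQ(i)$ of $2$-power conductor, with $2$ inverted. The proofs compute no zeta values and no regulators. They rest on a criterion which deduces exhaustion from the size, modulo $p$, of the Galois orbit of one pro-$p$ path.
\end{abstract}

\maketitle

\section{Introduction}

\segment{i1}{}
Let $R$ be the ring of $S$-integers of a number field, with $S$ finite, and let $A(R)$ be the graded Hopf algebra of the category $\Mot(R)$ of mixed Tate motives over $R$. Thanks to Borel, the dimension of every graded piece $A(R)_n$ is known. Producing enough elements to span it is a different matter. The natural candidates are Goncharov's motivic iterated integrals
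\[
I(a;c_1\cdots c_n;b), \quad\text{which lift}\quad \int_a^b \frac{dt}{t-c_1}\cdots\frac{dt}{t-c_n}.
\]

Dan-Cohen and Wewers \cite{DCW} showed that this problem stands at the entrance to Kim's approach to the unit equation. The coefficients of Kim's $p$-adic equations are periods of elements of $A(R)$, and writing them down requires a concrete basis. They therefore asked for \emph{exhaustion} of $A(R)$ by iterated integrals which are themselves unramified over $R$. For $R=\ZZ[1/m!]$ (their \emph{Archimedean condition}) they expressed the hope that a single punctured line suffices in all weights, and they proved exhaustion in weights $1$ and $2$.

\segment{i2}{}
Results of this kind are rare. Brown \cite{Br} treated $\ZZ$. Deligne \cite{De2} treated $\ZZ[\zeta_N,1/N]$ for $N=2,3,4,8$, as well as $\ZZ[\zeta_6]$, and Hirose \cite{Hi} extended this to all $N$ which are powers of $2$ or of $3$. In each case the field is cyclotomic, at most one prime is inverted, and the punctures lie in $\{0,\infty\}\cup\mu_N$. For $N\ge5$ prime, Goncharov \cite{Go1} showed that these punctures do not suffice.

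Recently Kupers, Rudenko and Sierra \cite{KRS} proved Goncharov's conjecture that iterated integrals span $A(F)$ for every number field $F$. There the punctures depend on the motive, and their ramification is not controlled. The question for a fixed ring and a fixed line is left open.

\segment{thmA}{}
Our first result concerns three primes at once. Let $\zeta=e^{2\pi i/8}$.

\begin{theorem}
The iterated integrals $I(-\zeta;w;\sqrt2)$, where $w$ runs over the words in $\{0\}\cup\mu_8$, span $A(\ZZ[\zeta,1/30])$. In particular, the torsor of paths from $-\zeta$ to $\sqrt 2$ on $\Gm\setminus\mu_8$ generates the Tannakian category $\Mot(\ZZ[\zeta,1/30])$.
\end{theorem}

\noindent
The primes $3$ and $5$ enter through the equation $(\sqrt2)^8-1=15$. Since $A(\ZZ[1/30])$ is a subalgebra of $A(\ZZ[\zeta,1/30])$, we obtain the following.

\begin{corollary}
In every weight, each element of $A(\ZZ[1/30])$ is a $\QQ$-linear combination of these iterated integrals, all of which are unramified outside $2$, $3$ and $5$.
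\end{corollary}

\segment{thmB}{}
Our second result leaves the cyclotomic fields. Multiplication by $1+i$ on the lemniscatic elliptic curve induces the rational function
\[
f(t)=\frac{2it}{1-t^2}.
\]
For $n\ge0$, let $C_n$ be the set of finite points of $f^{-n}\{0,1,-1,\infty\}$, and choose $b_n\in f^{-n}(i)$. Then $F_n=\QQ(i,b_n)$ is the ray class field of $\QQ(i)$ of conductor $(1+i)^{n+3}$. It is nonabelian over $\QQ$ for $n\ge2$.

\begin{theorem}
For every $n\ge 0$, the iterated integrals $I(0;w;b_n)$, where $w$ runs over the words in $C_n$, span $A(\Oo_{F_n}[1/2])$. In particular, the torsor of paths from $0$ to $b_n$ on $\Aff^1\setminus C_n$ generates $\Mot(\Oo_{F_n}[1/2])$.
\end{theorem}

\begin{corollary}
Let $L$ be any number field contained in an abelian extension of $\QQ(i)$ unramified outside $2$. Then all mixed Tate motives over $\Oo_L[1/2]$, after base change to one of the fields $F_n$, belong to the category generated by one punctured line with good reduction outside $2$.
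\end{corollary}

\noindent
Examples are $L=\QQ(\sqrt[4]{2})$ and $L=\QQ(\sqrt{1+i})$. The Galois group of the whole tower over $\QQ(i)$ is $\ZZ_2^2$, and the $2$-power cyclotomic fields form a $\ZZ_2$-extension inside it.

\segment{i5}{}
The proofs of Brown, Deligne and Hirose depend on knowing, at least to leading order, how a generator of the motivic Lie algebra acts in \emph{each} weight. Distribution relations supply this at roots of unity. For the configurations above we have no such formulas, and we do without them.

Instead, we let the absolute Galois group act on a pro-$p$ path. The linear span of the orbit is bounded from above in terms of $A(R)$, and the bound can be attained only if exhaustion holds (Proposition \ref{criterion}). The span is bounded from below by reducing modulo $p$, where the action is governed to first order by the Kummer characters of the differences of the given points (Lemma \ref{firstorder}). Thus a computation in weight one can prove exhaustion in all weights. The generators of higher weight are accounted for by the Kummer character of a root of unity, which has no counterpart with rational coefficients. As an illustration, Segment \ref{example} recovers the theorems of Deligne and Hirose for $N=4,8,16,\dots$ in a few lines.

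Two further ingredients are needed. Section 4 shows how to invert a prime at which an endpoint meets a single puncture; with it, Theorem \ref{thmA} is proved in Section 5. Section 6 shows how to carry the lower bound up a tower of double covers, and proves Theorem \ref{thmB}.

Reduction modulo $2$ or $3$ as a way to prove independence goes back to Deligne \cite{De2}, who works in the de Rham realization. The study of iterated integrals as functions on the Galois group is due to Ihara \cite{Ih}, Wojtkowiak \cite{Wo} and Goncharov \cite{Go2}, and towers of genus zero covers are the subject of Anderson--Ihara \cite{AI}. Sharifi \cite{Sh} passes between pro-$p$ and prounipotent statements in the direction opposite to ours.

\segment{i6}{}
We do not prove the hope of Dan-Cohen and Wewers in general. Theorem \ref{thmA} gives a form of it for $m=5$ and $m=6$, with exactly the required ramification and a single line for all weights. However, our punctures and endpoints are defined over the \'etale extension $\ZZ[\zeta,1/30]$, whereas theirs are rational. For $m\ge7$ we prove nothing.

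\section{Exhaustion by the paths on one line}

\segment{review}{Review of mixed Tate motives}
Let $F$ be a number field and $R\subset F$ a ring of $S$-integers, with $S$ finite. We use the following facts from \cite[\S\S1--2]{DG}. The Tannakian group of $\Mot(R)$ at the canonical fiber functor is $G(R)=U(R)\rtimes\Gm$, with $U(R)$ prounipotent, and $A(R)=\Oo(U(R))$. The graded dual $\Uu(R)$ of $A(R)$ is the enveloping algebra of a graded Lie algebra $\nN(R)$, which we place in positive degrees. This Lie algebra is free, on generators dual to $R^\times\otimes\QQ$ in degree $1$ and to $K_{2n-1}(F)\otimes\QQ$ in each degree $n\ge2$.

Suppose that $F$ is totally imaginary with $r$ complex places, and that $S$ consists of one prime. Then there are $r$ generators in every degree, so
\[
\sum_n \dim A(R)_n\,t^n=\frac{1-t}{1-(r+1)t},
\qquad\text{and}\qquad
\sum_{\substack{j,n\ge0\\ j+n\le m}}\dim A(R)_n=\sum_{k=0}^m(r+1)^k. \tag{$*$}
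\]

\segment{config}{Configurations}
A \emph{configuration over $R$} is a triple $(a,C,b)$, with $C\subset F$ finite and nonempty and $a,b\in F$, such that
\[
x-c\in R^\times\cup\{0\}\qquad\text{for all } c\in C,\ x\in C\cup\{a,b\}.
\]
No condition is imposed on $a-b$ as such. An endpoint which belongs to $C$ stands for the tangent vector $\partial/\partial t$ at that puncture.

For a word $w$ of length $n$ in $C$, the iterated integral $I(a;w;b)$ belongs to $A(R)_n$ \cite[\S1.3]{Go2}. In weight one,
\[
I(a;c;b)=\frac{b-c}{a-c}\in R^\times\otimes\QQ,
\]
where vanishing factors are omitted.

\segment{module}{The module of paths}
The module of paths from $a$ to $b$ on $\Aff^1\setminus C$ is a pro-object of $\Mot(R)$ \cite[\S\S3--4]{DG}. Its canonical realization is the completion of the space $M(a,C,b)$ spanned by the words in $C$, graded by length. If $1$ is the empty word and $u\in\Uu(R)$, then
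\[
u\cdot1=\sum_w\langle u,I(a;w;b)\rangle\,w.
\]
Goncharov's coproduct formula \cite[Theorem 1.2]{Go2} says that $x\in\nN(R)$ acts by insertion:
\[
x\cdot c_1\cdots c_k=\sum_{j=0}^k\sum_w\langle x,I(c_j;w;c_{j+1})\rangle\; c_1\cdots c_j\,w\,c_{j+1}\cdots c_k, \tag{$*$}
\]
where $c_0=a$ and $c_{k+1}=b$.

\segment{exhaust}{Definition}
A configuration $(a,C,b)$ over $R$ \emph{exhausts} $R$ if the integrals $I(a;w;b)$ span $A(R)$. Equivalently, the map
\[
\Uu(R)\to M(a,C,b),\qquad u\mapsto u\cdot 1,
\]
is injective. In that case $G(R)$ acts faithfully on the module of paths, which therefore generates $\Mot(R)$. Exhaustion persists when $C$ is enlarged, as long as the triple remains a configuration over $R$.

\section{Galois orbits of paths}

\segment{orbits}{}
Let $(a,C,b)$ be a configuration over $R$, let $Y=\Aff^1\setminus C$, and let $p$ be a prime. Let $\pi$ be the pro-$p$ fundamental group of $Y_{\bar F}$ at $a$, and $P$ the $\pi$-torsor of pro-$p$ paths from $a$ to $b$. The absolute Galois group $G_F$ acts on both. The group $\pi$ is free on loops $x_c$ around the points $c\in C$. So, for $k=\ZZ_p$ or $\FF_p$, the algebra $k[[\pi]]$ consists of the noncommutative power series in the $x_c-1$, and $k[[P]]$ is a free module of rank one over it. We write $J$ for the augmentation ideal. For $\gamma\in P$, set
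\[
d_m(\gamma)=\dim_{\FF_p}\big(\text{span of the orbit } G_F\cdot\gamma \text{ in } \FF_p[[P]]/J^{m+1}\big).
\]

\segment{criterion}{A criterion for exhaustion}
Let $\chi$ denote the $p$-adic cyclotomic character.

\begin{proposition}
The configuration $(a,C,b)$ exhausts $R$ if some $\gamma\in P$ satisfies one of the following conditions.
\begin{itemize}
\item[(i)] For all $m$, we have $d_m(\gamma)\ge\sum_{j+n\le m}\dim A(R)_n$.
\item[(ii)] The path $\gamma$ is fixed by an element $\phi\in G_F$ with $\chi(\phi)$ of infinite order, and for all $m$ we have $d_m(\gamma)\ge\sum_{n\le m}\dim A(R)_n$.
\end{itemize}
\end{proposition}

\begin{proof}
The $p$-adic \'etale realization is a fiber functor on $\Mot(R)$. Every $G(R)$-torsor over $\QQ_p$ is trivial, so we may choose an isomorphism between this functor and the canonical one over $\QQ_p$. Then $G_F$ acts through a homomorphism $\rho:G_F\to G(R)(\QQ_p)$. Writing $M=M(a,C,b)$, we obtain an identification
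\[
V:=\big(\ZZ_p[[P]]/J^{m+1}\big)\otimes\QQ_p=(M/M_{>m})\otimes\QQ_p.
\]
Decompose the image of $\gamma$ in $V$ into homogeneous components $\gamma_0+\dots+\gamma_m$. Here $\gamma_0$ is a nonzero multiple of $1$. Consider the linear map
\[
\Phi:\bigoplus_{j+n\le m}\Uu(R)_n\otimes\QQ_p\to V,\qquad (u_{j,n})\mapsto\sum u_{j,n}\gamma_j.
\]
Its image is graded and stable under $\Uu(R)$, hence stable under $G(R)$. It contains $\gamma$, and so it contains the Galois orbit of $\gamma$.

Elements of a lattice which are independent modulo $p$ are independent. Hence $\Phi$ has rank at least $d_m(\gamma)$. Under (i), $\Phi$ is therefore injective. Restricting to $j=0$ and letting $m$ grow, we find that $u\mapsto u\cdot1$ is injective.

Under (ii), write $\rho(\phi)=u\lambda$ with $u\in U(R)(\QQ_p)$ and $\lambda\in\Gm(\QQ_p)$. The element $\lambda$ acts on each $\nN(R)_k$ by a scalar different from $1$. Conjugating successively by elements of $\exp(\nN(R)_k\otimes\QQ_p)$, $k=1,2,\dots$, we can remove $u$. So the isomorphism of fiber functors may be chosen with $\rho(\phi)=\lambda$. Since $\phi$ fixes $\gamma$, we then have $\gamma=\gamma_0$, and the preceding argument applies to the summands with $j=0$ alone.
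\end{proof}

\segment{frob}{}
Paths as in (ii) come from congruences.

\begin{lemma}
Suppose that $a,b\notin C$, and that $a-b$ lies in a nonzero prime $\qq$ of $R$ not dividing $p$. Then some $\gamma\in P$ is fixed by a Frobenius element $\phi$ at $\qq$, and $\chi(\phi)$ has infinite order.
\end{lemma}

\begin{proof}
After a translation we may assume $0\in C$. Then $C\cup\{\infty\}$ is an \'etale divisor on $\PP^1_R$, and $a,b$ are sections of its complement. Specialization \cite[XIII]{SGA} identifies $P$ with the torsor of pro-$p$ paths on the geometric fiber over $\qq$, compatibly with the decomposition group. On that fiber the two endpoints coincide, and we take the constant path. Finally, $\chi(\phi)$ is the norm of $\qq$.
\end{proof}

\segment{firstorder}{The action to first order}
From now on $p=2$, $i\in F$ and $b\notin C$. In this segment we also allow $a$ to be a tangent vector $v\,\partial/\partial t$ at a puncture $c$, with $v\in F^\times$; in that case $a-c$ is to be read as $v$.

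Let $\Lambda=\FF_2[[\pi]]$. Its associated graded for the $J$-adic filtration is the free algebra $\FF_2\langle e_c\rangle$, where $e_c$ is the class of $x_c-1$. Given $\gamma\in P$, identify $\Lambda$ with $\FF_2[[P]]$ by $\lambda\mapsto\gamma\lambda$. An element $\sigma\in G_F$ then acts on $\FF_2[[P]]$ by
\[
\lambda\mapsto h_\sigma\cdot{}^\sigma\!\lambda,\qquad h_\sigma=\gamma^{-1}\sigma(\gamma)\in\pi,
\]
where $\lambda\mapsto{}^\sigma\!\lambda$ is the action on the fundamental group.

Let $\kappa=\kappa_\sigma:F^\times\to\FF_2$ be the Kummer character of $\sigma$, so that $\sigma\sqrt u=(-1)^{\kappa(u)}\sqrt u$. Define two linear forms and a derivation by
\[
\alpha=\sum_c\kappa(a-c)e_c,\qquad \beta=\sum_c\kappa(b-c)e_c,\qquad \delta(e_c)=\sum_{c'\ne c}\kappa(c-c')[e_c,e_{c'}].
\]
The following is standard; compare \cite{Ih,Wo}.

\begin{lemma}
We have $h_\sigma-1\equiv\alpha+\beta \pmod{J^2}$. The map $\lambda\mapsto{}^\sigma\!\lambda-\lambda$ sends $J^k$ into $J^{k+1}$ and induces the derivation $\delta+\ad\alpha$. Consequently, the operator $\sigma-1$ on $\FF_2[[P]]$ raises the $J$-adic filtration by one, and induces
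\[
\theta_\sigma(m)=\beta m+m\alpha+\delta(m).
\]
\end{lemma}

\begin{proof}
The coefficient of $e_c$ in the class of a loop is its monodromy on $\sqrt{t-c}$. For the loop $\gamma^{-1}\sigma(\gamma)$ this is $\kappa(a-c)+\kappa(b-c)$, which proves the first statement.

Next, ${}^\sigma\! x_c=h_c^{-1}x_c^{\chi(\sigma)}h_c$, where $h_c$ is defined like $h_\sigma$ using a path from $a$ to a tangent vector at $c$. Since $i\in F$, we have $\chi(\sigma)\equiv1\pmod 4$, and so $x_c^{\chi(\sigma)}\equiv x_c\pmod{J^4}$. Applying the first statement to $h_c$, we get
\[
{}^\sigma\! x_c-x_c\equiv\Big[e_c,\ \sum_{c'\ne c}\big(\kappa(a-c')+\kappa(c-c')\big)e_{c'}\Big]\pmod{J^3}.
\]
This is the second statement. The third follows, because $(\alpha+\beta)m+[\alpha,m]=\beta m+m\alpha$.
\end{proof}

Let $W\subset\FF_2\langle e_c\rangle$ be the smallest subspace which contains $1$ and is stable under all the $\theta_\sigma$. The element $(\sigma_1-1)\cdots(\sigma_k-1)\gamma$ lies in the span of the orbit of $\gamma$, and its class in degree $k$ is $\theta_{\sigma_1}\cdots\theta_{\sigma_k}(1)$. Hence, for every $\gamma\in P$,
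\[
d_m(\gamma)\ge\sum_{k\le m}\dim W_k. \tag{$*$}
\]

\segment{example}{Example}
Take $F=\QQ(i)$ and the configuration $(0,\{0,1\},i)$. Here $\alpha=0$ and $\delta=0$. The form $\beta$ is arbitrary, since $i$ and $i-1$ are independent modulo squares. So $W$ is the whole algebra, and the orbit of any path spans $\FF_2[[P]]/J^{m+1}$ for all $m$. This means that $G_F$ acts transitively on $P$.

Now lift paths along $t\mapsto t^{2^n}$, and fix $\xi$ with $\xi^{2^n}=i$. The paths whose lifts end at $\xi$ form the path torsor of the configuration $(0,\{0\}\cup\mu_{2^n},\xi)$, and $G_{\QQ(\xi)}$ permutes them transitively. For this configuration we therefore have $d_m=\sum_{k\le m}(2^n+1)^k$. By \ref{review}($*$) and Proposition \ref{criterion}(i), it exhausts $\ZZ[\xi,1/2]$. This is the result of \cite{De2} for $n\le1$, and of \cite{Hi} in general.

\section{Inverting a prime}

\segment{invert}{}
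Let $\qq$ be a nonzero prime of $R$, and let $\Spec R'=\Spec R\setminus\{\qq\}$.

\begin{proposition}
Suppose that $(a,C,b)$ and $(c,C,b)$ are configurations which exhaust $R$, where $c\notin C$. Suppose that
\[
a-c\in R^\times\cup\{0\}\qquad\text{and}\qquad b-c\in R'^\times\setminus R^\times.
\]
Then $(a,C\cup\{c\},b)$ exhausts $R'$.
\end{proposition}

\begin{proof}
The triple is clearly a configuration over $R'$, and the hypotheses imply $b\notin C\cup\{a,c\}$. Let $\tau\in\nN(R')_1$ be the valuation at $\qq$, normalized by $\tau(b-c)=1$. Lift a set of free generators of $\nN(R)$ to $\nN(R')$. Together with $\tau$, the lifts generate $\nN(R')$ freely. Writing $\Uu=\Uu(R)$, we therefore have
\[
\Uu(R')=\bigoplus_{k\ge0}\Uu^{(k)},\qquad \Uu^{(0)}=\Uu,\qquad \Uu^{(k)}=\Uu\,\tau\,\Uu^{(k-1)}\cong\Uu\otimes\Uu^{(k-1)}.
\]

Decompose $M(a,C\cup\{c\},b)=\bigoplus_kM^k$ according to the number of occurrences of the letter $c$. Among the differences which appear in \ref{module}($*$), only $b-c$ has nonzero valuation at $\qq$. Hence $\tau$ acts by $m\mapsto mc$.

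An element $x\in\nN(R)$ never decreases the number of $c$'s. Let $x^0$ be the part of its action which preserves this number; it inserts words in $C$ only. On $M^0$ it is the action on $M(a,C,b)$. For $k\ge1$, cutting each word just after its last $c$ gives a decomposition
\[
M^k=N^k\otimes M(c,C,b),
\]
where $N^k\subset M^k$ is spanned by the words ending in $c$. By \ref{module}($*$) we have $x^0=x'\otimes1+1\otimes x$ for some operator $x'$ on $N^k$.

For $v\in\Uu^{(k)}$, the element $v\cdot1$ lies in $\bigoplus_{l\ge k}M^l$. Let $\bar v$ be its component in $M^k$. It suffices to show that $v\mapsto\bar v$ is injective for each $k$. For $k=0$ this holds because $(a,C,b)$ exhausts $R$.

Let $k\ge1$. If $u\in\Uu$ is homogeneous and $v\in\Uu^{(k-1)}$, then
\[
\overline{u\tau v}=\bar vc\otimes(u\cdot1)+\big(\text{terms whose second factor has degree}<\deg u\big).
\]
Write a nonzero element of $\Uu^{(k)}$ as $\sum u_j\tau v_j$, with the $u_j$ homogeneous and linearly independent and the $v_j$ nonzero. Let $d=\max\deg u_j$. The part of its image whose second factor has degree $d$ is
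\[
\sum_{\deg u_j=d}\bar v_jc\otimes(u_j\cdot1).
\]
The $u_j\cdot1$ are independent because $(c,C,b)$ exhausts $R$, and the $\bar v_j$ are nonzero by induction. So this sum is nonzero.
\end{proof}

\section{The case $R=\ZZ[\zeta_8,1/30]$}

\segment{squares}{Square classes}
In this section $F=\QQ(\zeta)$ and $R_0=\ZZ[\zeta,1/2]$. The elements $-1$, $i$ and $2$ are squares in $F$, and
\[
1-i=(1-\zeta)(1+\zeta),\qquad \sqrt2=\zeta(1-i),\qquad \sqrt2+1=\frac1{\sqrt2-1}=-i\,\frac{1+\zeta}{1-\zeta}.
\]
The elements $\zeta$, $1-\zeta$ and $1+\zeta$ are independent modulo squares. Indeed, $1\pm\zeta$ are uniformizers at $2$, so we need only know that $\zeta$, $\sqrt2$ and $\sqrt2+1$ are not squares. This is clear for $\zeta$, and the square roots of the other two generate non-Galois extensions of $\QQ$.

Hence the triple
\[
(k_0,k_1,k_2)=\big(\kappa_\sigma(\zeta),\ \kappa_\sigma(1-\zeta),\ \kappa_\sigma(1+\zeta)\big)
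\]
takes every value in $\FF_2^3$. We write $\theta_{k_0k_1k_2}$ for the corresponding operator, and set $\epsilon=k_1+k_2$. Thus
\[
\kappa(1\pm i)=\kappa(\sqrt2\pm1)=\epsilon,\qquad \kappa(\sqrt2)=k_0+\epsilon.
\]

\segment{base}{}
The argument begins with two configurations having three punctures each in the affine line.

\begin{lemma}
The configurations $(-\zeta,\{0,1,-1\},\sqrt2)$ and $(i,\{0,\zeta,\zeta^{-1}\},\sqrt2)$ exhaust $R_0$.
\end{lemma}

\begin{proof}
Both are configurations over $R_0$, since $\sqrt2=\zeta+\zeta^{-1}$. We have
\[
(\sqrt2-i)(\sqrt2+i)=3,\qquad(\sqrt2+\zeta)(\sqrt2+\zeta^{-1})=5. \tag{$*$}
\]
So in each case the two endpoints are congruent modulo an odd prime. By Lemma \ref{frob}, Proposition \ref{criterion}(ii) and \ref{firstorder}($*$), it suffices to show that $\dim W_n\ge\dim A(R_0)_n$ for all $n$.

In each case we will choose a basis $e_0,\xi,\eta$ of the space of linear forms. Put
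\[
\xi_j=(\ad e_0)^j\xi,\qquad \eta_j=(\ad e_0)^j\eta\qquad(j\ge0).
\]
These elements freely generate a subalgebra $N$. Indeed, their lexicographically leading words $e_0^j\xi$ and $e_0^j\eta$ form a prefix code: none is an initial segment of another. The algebra $N$ has two generators in each degree, so $\dim N_n=\dim A(R_0)_n$.

\emph{The first configuration.} Here $\delta=0$, and
\[
\alpha=k_0e_0+k_2e_1+k_1e_{-1},\qquad\beta=(k_0+\epsilon)e_0+\epsilon(e_1+e_{-1}).
\]
Take $\xi=e_1+e_{-1}$ and $\eta=e_0+e_1$. Then
\[
\theta_{100}=\ad e_0,\qquad\theta_{011}(m)=m\xi,\qquad\theta_{101}(m)=m\eta+\xi m.
\]
Taking repeated commutators with $\theta_{100}$, we see that $W$ is stable under the operators
\[
m\mapsto m\xi_j\qquad\text{and}\qquad m\mapsto m\eta_j+\xi_jm.
\]
So, for each monomial in the $\xi_j$ and $\eta_j$, the space $W$ contains the sum of that monomial and of monomials with fewer $\eta$'s. By induction on the number of $\eta$'s, $W\supset N$.

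\emph{The second configuration.} Multiplication by $\zeta$ carries it to the isomorphic configuration $(\zeta^3,\{0,1,i\},1+i)$. Since $\zeta^3-1=-\zeta^{-1}(1+\zeta)$ and $\zeta^3-i=-i(1-\zeta)$, we find
\[
\alpha=k_0e_0+(k_0+k_2)e_1+k_1e_i,\qquad\beta=\epsilon e_0,\qquad\delta e_0=0,\qquad\delta e_1=\delta e_i=\epsilon[e_1,e_i].
\]
Take $\xi=e_1+e_i$ and $\eta=e_0+e_1$. Then
\[
\theta_{011}(m)=m\xi,\qquad\theta_{100}(m)=m\eta,\qquad\theta:=\theta_{101}=\ad e_0+\delta.
\]
In the last operator, $\delta\xi=0$ and $\delta\eta=[e_1,\xi]=\xi_1+[\eta,\xi]$. Thus $\theta$ is a derivation which preserves $N$. Modulo products of generators of $N$, it acts by
\[
\xi_j\mapsto\xi_{j+1},\qquad\eta_j\mapsto\eta_{j+1}+\xi_{j+1}.
\]
It follows that the elements $\theta^j\xi$ and $\theta^j\eta$ generate $N$. Taking commutators with $\theta$ shows that $W$ is stable under right multiplication by each of them. So $W\supset N$.
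\end{proof}

\segment{proofA}{Proof of Theorem \ref{thmA}}
Let $b=\sqrt2$ and $B_0=\{0,\pm1,\zeta^{\pm1}\}$. The remaining eighth roots of unity are
\[
c_1=i,\qquad c_2=-i,\qquad c_3=-\zeta^{-1},\qquad c_4=-\zeta.
\]
Each of $3$ and $5$ is a product of two distinct primes of $F$. By \ref{base}($*$), the four elements $b-c_j$ generate these four primes. Put
\[
R_j=R_{j-1}[1/(b-c_j)],\qquad B_j=B_{j-1}\cup\{c_j\}\qquad(1\le j\le4).
\]

We claim that $(c_l,B_j,b)$ exhausts $R_j$ whenever $l\ge j$. For $j=0$ this follows from Lemma \ref{base} and its complex conjugate, by enlarging the set of punctures to $B_0$. If $l\ge j\ge1$, then $(c_l,B_{j-1},b)$ and $(c_j,B_{j-1},b)$ exhaust $R_{j-1}$ by induction, and $c_l-c_j\in R_0^\times\cup\{0\}$. Proposition \ref{invert} now gives the claim.

The case $j=l=4$ says that $(-\zeta,\{0\}\cup\mu_8,\sqrt2)$ exhausts $\ZZ[\zeta,1/30]$. \qed

\section{The case of the lemniscatic tower}

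\segment{tower}{The fields}
Let $K=\QQ(i)$ and $\varpi=1+i$. Let $E$ be the elliptic curve $v^2=u^3-u$, which has complex multiplication by $\ZZ[i]$. The function $t=1/u$ identifies $E/\{\pm1\}$ with $\PP^1$, and the addition law gives $t\circ[\varpi]=f\circ t$. The critical points of $f$ are $\pm i$, and its critical values are $\pm1$. Set
\[
D_j=C_j\cup\{\infty\}=f^{-j}\{0,\pm1,\infty\}=t\big(E[\varpi^{j+2}]\big),\qquad Y_j=\PP^1\setminus D_j.
\]
Thus $D_1=D_0\cup\{\pm i\}$, and $f:Y_{j+1}\to Y_j$ is an \'etale double cover.

Choose the points $b_j$ so that $f(b_{j+1})=b_j$. Each $b_j$ is the image under $t$ of a generator of the $\ZZ[i]$-module $E[\varpi^{j+3}]$. An element of $G_K$ fixes $b_j$ if and only if it acts on this module by $\pm1$. So $F_j=K(b_j)$ contains $C_{j+1}$.

\begin{lemma}
The field $F_j$ is the ray class field of $K$ of conductor $\varpi^{j+3}$. It has degree $2^j$ over $K$, and it has one prime above $2$. The triple $(0,C_j,b_j)$ is a configuration over $\Oo_{F_j}[1/2]$.
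\end{lemma}

\begin{proof}
The ray class field is generated by the finite values of $u^2$ on $E[\varpi^{j+3}]$ \cite[II.5.6]{Si}, so it is contained in $F_j$. Its degree is $\#(\ZZ[i]/\varpi^{j+3})^\times/4=2^j$. It is totally ramified at $\varpi$, since $K$ has class number one. On the other hand, $G_K$ fixes $D_1$ pointwise, so it acts on $E[\varpi^{j+3}]$ by scalars congruent to $\pm1$ modulo $\varpi^3$. Hence $[F_j:K]\le2^j$, and the two fields agree.

Modulo an odd prime, $f$ reduces to a map of degree $2$ with critical values $\pm1$. So the iterated preimages of $\{0,\pm1,\infty\}$ have the same cardinality as in characteristic zero. It follows that the points of $D_{j+1}$ remain distinct modulo every odd prime.
\end{proof}

\segment{groups}{The groups}
Fix $n$ for the rest of the section. For $0\le j\le n$, let $a_j$ be the tangent vector $(2i)^{n-j}\,\partial/\partial t$ at $0$. Since $f'(0)=2i$, the map $f$ sends $a_{j+1}$ to $a_j$. The geometric pro-$2$ fundamental groups $\pi_j$ of $(Y_j,a_j)$ form a chain
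\[
\pi_0\supset\pi_1\supset\dots\supset\pi_n
\]
in which each step has index $2$. Let $\psi_j:\pi_j\to\FF_2$ be the character with kernel $\pi_{j+1}$.

Choose a path $\gamma$ from $a_n$ to $b_n$ on $Y_n$, and use the same letter for its images on the curves $Y_j$. The torsor of paths from $a_j$ to $b_j$ on $Y_j$ is then the subset $\gamma\pi_j$ of $\gamma\pi_0$, and the inclusion is equivariant for $G_j:=G_{F_j}$. In particular $h_\sigma\in\pi_j$ for $\sigma\in G_j$. The lift of $\sigma(\gamma)$ to $Y_{j+1}$ ends at $\sigma(b_{j+1})$. Therefore, for $\sigma\in G_j$,
\[
\psi_j(h_\sigma)=0\iff\sigma\in G_{j+1}. \tag{$*$}
\]

Let $x_0,x_1,x_{-1}\in\pi_0$ be loops around the finite punctures, with $x_0$ the local loop at the base point. Set
\[
g=x_1x_0,\qquad s=x_1x_{-1}.
\]
Then $g,s,x_0$ is a basis of $\pi_0$.

Write $E(\CC)=\CC/\ZZ[i]$ and $T=\ZZ_2[i]$. The covering $\CC\setminus\frac12\ZZ[i]\to Y_0(\CC)$ gives an action of $\pi_0$ on $T$ by maps $w\mapsto\pm w+\lambda$, and
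\[
\pi_j=\{x\in\pi_0: x(0)\in\varpi^jT\}.
\]
The loop $x_0$ acts by $w\mapsto-w$. The points $t=\pm1$ are the images of the two $2$-torsion points not killed by $\varpi$. So $x_{\pm1}$ act by $w\mapsto\lambda_\pm-w$, where $\{\lambda_+,\lambda_-\}\equiv\{1,i\}\pmod 2$. Thus $g$ acts as translation by a unit of $T$, and $s$ as translation by a generator of $\varpi T$. Define
\[
z_0=g,\qquad z_1=s,\qquad z_{j+2}=z_j^2.
\]
Then $z_j$ acts as translation by a generator of the ideal $\varpi^jT$.

\segment{filtration}{A filtration}
In contrast with Example \ref{example}, the Galois group does not act transitively here, since there are more punctures than independent Kummer classes. We will show instead that, to leading order for a suitable filtration, it acts like the free factor of $\pi_0$ generated by $g$ and $s$.

Give the variables $g-1$, $s-1$, $x_0-1$ of $\Lambda=\FF_2[[\pi_0]]$ the orders $3$, $4$, $3$ respectively. Let $\nu(\lambda)$ be the least order of a monomial occurring in $\lambda$. The associated graded algebra $\gr\Lambda$ is free on three generators. For $x\in\pi_0$ put $|x|=\nu(x-1)$, and if $x\ne1$ let $\bar x\in\gr\Lambda$ be the leading form of $x-1$. The numbers $|z_j|$ form the increasing sequence $3,4,6,8,12,16,\dots$.

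\begin{lemma}
If $x\in\pi_j$ and $|x|>|z_j|$, then $\psi_j(x)=0$.
\end{lemma}

\begin{proof}
The group $\pi_0$ acts on $\FF_2[[T]]=\FF_2[[X,Y]]$, where $1+X=[g(0)]$ and $1+Y=[s(0)]$. The elements $g-1$ and $s-1$ act as multiplication by $X$ and by $Y$. The element $x_0$ acts as the ring automorphism
\[
X\mapsto X+X^2+\cdots,\qquad Y\mapsto Y+Y^2+\cdots.
\]
Give $X$ and $Y$ the orders $3$ and $4$. Then each of the three variables of $\Lambda$ raises orders by at least its own order. Hence $(x-1)\cdot1=[x(0)]-1$ has order at least $|x|$.

If $\psi_j(x)=1$, then $[x(0)]=[z_j(0)]^k[z_{j+1}(0)]^l$ with $k\in\ZZ_2^\times$ and $l\in\ZZ_2$. So $[x(0)]-1$ has order exactly $|z_j|$, and $|x|\le|z_j|$.
\end{proof}

\segment{realize}{Definition}
Let $G_K$ act on $\Lambda\cong\FF_2[[\gamma\pi_0]]$ by $\lambda\mapsto h_\sigma\cdot{}^\sigma\!\lambda$. We say that $\sigma\in G_K$ \emph{realizes} $x\in\pi_0\setminus\{1\}$ if
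\[
\nu\big(h_\sigma\cdot{}^\sigma\!\lambda-x\lambda\big)>\nu(\lambda)+|x|\qquad\text{for all }\lambda\ne0.
\]
Equivalently, $\sigma-1$ raises orders by at least $|x|$ and induces left multiplication by $\bar x$ on $\gr\Lambda$.

Suppose that $\sigma$ realizes $x$ and $\tau$ realizes $z$. Write $(z,x)=zxz^{-1}x^{-1}$. We have the following rules.
\begin{itemize}
\item[(a)] $|x^{-1}h_\sigma|>|x|$.
\item[(b)] $\tau^2$ realizes $z^2$, whose leading form is $\bar z^2$.
\item[(c)] If $[\bar z,\bar x]\ne0$, then $(\tau,\sigma)$ realizes $(z,x)$, whose leading form is $[\bar z,\bar x]$.
\item[(d)] If $|x|<|z|$, then each of $\sigma$ and $\sigma\tau$ realizes each of $x$ and $xz$, and $\overline{xz}=\bar x$.
\item[(e)] If $|x|=|z|$ and $\bar x\ne\bar z$, then $\sigma\tau$ realizes $xz$, and $\overline{xz}=\bar x+\bar z$.
\end{itemize}
For (a), take $\lambda=1$. The other rules follow by comparing leading terms in the identities
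\begin{gather*}
\tau^2-1=(\tau-1)^2,\qquad(\tau,\sigma)-1=[\tau-1,\sigma-1]\,\tau^{-1}\sigma^{-1},\\
\sigma\tau-1=(\sigma-1)+(\tau-1)+(\sigma-1)(\tau-1),
\end{gather*}
and in the same identities for $x$ and $z$.

\segment{bottom}{}
The only Galois computation takes place at the bottom of the tower.

\begin{lemma}
Each of $g$ and $s$ is realized by an element of $G_K$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{firstorder} to $Y_0$, with endpoints $a_0$ and $i$. Since $-1$ and $2i$ are squares in $K$, we have $\alpha=0$ and $\kappa(2)=\kappa(i)$. Since $i-1=i\varpi$, we have
\[
\beta=\kappa(i)(e_0+e_1)+\kappa(\varpi)(e_1+e_{-1}),\qquad\delta e_0=0,\qquad\delta e_1=\delta e_{-1}=\kappa(i)[e_1,e_{-1}].
\]
The classes of $g-1$ and $s-1$ in $J/J^2$ are $e_0+e_1$ and $e_1+e_{-1}$. So, modulo $J^3$, the action of $\sigma$ on the fundamental group fixes $s$ and $x_0$, while
\[
{}^\sigma\! g-g\equiv\kappa(i)\,\big[(g-1)+(x_0-1),\,s-1\big].
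\]
The bracket has order $7$. Note also that $\nu\ge6$ on $J^2$ and $\nu\ge9$ on $J^3$.

The elements $i$ and $\varpi$ are independent modulo squares. Choose $\sigma$ with $(\kappa(i),\kappa(\varpi))=(1,0)$. Then $\nu(h_\sigma-g)\ge6$. Moreover, $\nu({}^\sigma\!\lambda-\lambda)\ge\nu(\lambda)+4$ for each of the three variables, and hence for all $\lambda$. Since
\[
h_\sigma\cdot{}^\sigma\!\lambda-g\lambda=(h_\sigma-g)\,{}^\sigma\!\lambda+g({}^\sigma\!\lambda-\lambda)
\]
and $|g|=3$, the element $\sigma$ realizes $g$.

Now choose $\sigma$ with $(\kappa(i),\kappa(\varpi))=(0,1)$. Then $\nu(h_\sigma-s)\ge6$ and $\nu({}^\sigma\!\lambda-\lambda)\ge\nu(\lambda)+5$. Since $|s|=4$, this element realizes $s$.
\end{proof}

\segment{climb}{Climbing the tower}

\begin{proposition}
For each $0\le j\le n$ there is a basis $\mathcal B_j$ of the free pro-$2$ group $\pi_j$, and a subset $\mathcal B_j'\subset\mathcal B_j$ with $2^j+1$ elements which contains $z_j$ and $z_{j+1}$, such that
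\begin{itemize}
\item[(1)] the leading forms $\bar x$, for $x\in\mathcal B_j$, freely generate a subalgebra of $\gr\Lambda$;
\item[(2)] every $x\in\mathcal B'_j$ is realized by an element of $G_j$.
\end{itemize}
\end{proposition}

\begin{proof}
For $j=0$ take $\mathcal B_0=\{g,s,x_0\}$ and $\mathcal B_0'=\{g,s\}$, and use Lemma \ref{bottom}.

Suppose that the statement holds for some $j<n$. Write $\psi=\psi_j$ and $z=z_j$, so that $\psi(z)=1$. If $\sigma\in G_j$ realizes $x\in\pi_j$ and $|x|\ge|z|$, then rule (a) and Lemma \ref{filtration} give
\[
\psi(h_\sigma)=\psi(x). \tag{$*$}
\]
Let $\tau\in G_j$ realize $z$. By ($*$) and \ref{groups}($*$), $\tau\notin G_{j+1}$.

First we adjust the basis. If $x\in\mathcal B_j\setminus\{z\}$ has $\psi(x)=1$, then $|x|\le|z|$ by Lemma \ref{filtration}, and we replace $x$ by $xz$. By rules (d) and (e), this preserves (1) and (2). The element $z_{j+1}$ is not affected. We may thus assume that $\psi$ vanishes on $\mathcal B_j\setminus\{z\}$.

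Next we adjust the Galois elements. Let $x\in\mathcal B'_j\setminus\{z\}$ be realized by $\sigma_x\in G_j$. If $|x|\ge|z|$, then $\sigma_x\in G_{j+1}$ by ($*$). If $|x|<|z|$, then both $\sigma_x$ and $\sigma_x\tau$ realize $x$, and one of them lies in $G_{j+1}$. So we may assume that $\sigma_x\in G_{j+1}$ in all cases.

By Schreier's theorem, $\pi_{j+1}=\ker\psi$ has the basis
\[
\mathcal B_{j+1}=\{z^2\}\cup\big\{x,\ (z,x)\ :\ x\in\mathcal B_j\setminus\{z\}\big\}.
\]
Its leading forms are $\bar z^2$, $\bar x$ and $[\bar z,\bar x]$. Order the words in the leading forms of $\mathcal B_j$ lexicographically, with $\bar z$ the largest letter. The leading words $\bar z\bar z$, $\bar x$, $\bar z\bar x$ form a prefix code, which proves (1).

Define $\mathcal B'_{j+1}$ by the same formula, with $\mathcal B'_j$ in place of $\mathcal B_j$. It has $2^{j+1}+1$ elements, and it contains $z_{j+1}$ and $z_{j+2}=z^2$. By rules (b) and (c), its elements are realized by $\tau^2$, $\sigma_x$ and $(\tau,\sigma_x)$, all of which lie in $G_{j+1}$. This proves (2).
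\end{proof}

\segment{proofB}{Proof of Theorem \ref{thmB}}
The subalgebra $\Lambda_n=\FF_2[[\pi_n]]$ of $\Lambda$ consists of the power series in the variables $x-1$, for $x\in\mathcal B_n$. By \ref{climb}(1), the order of such a series is the least order of a monomial in these variables which occurs in it.

Let $y_1,\dots,y_k\in\mathcal B'_n$, and let $\sigma_1,\dots,\sigma_k\in G_n$ realize them. The element $(\sigma_1-1)\cdots(\sigma_k-1)\gamma$ belongs to $\gamma\Lambda_n$, and its leading form is $\bar y_1\cdots\bar y_k$. Hence
\[
(\sigma_1-1)\cdots(\sigma_k-1)\gamma=\gamma\Big((y_1-1)\cdots(y_k-1)+\text{monomials of larger order}\Big).
\]
As $(y_1,\dots,y_k)$ runs over all sequences of length $k\le m$, these elements form a unitriangular system. They remain linearly independent after we discard the monomials of length greater than $m$, that is, modulo the $(m+1)$-st power of the augmentation ideal of $\Lambda_n$.

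For the configuration $(0,C_n,b_n)$ over $F_n$, we conclude that
\[
d_m(\gamma)\ge\sum_{k=0}^m(2^n+1)^k.
\]
By Lemma \ref{tower}, formula \ref{review}($*$) applies to $R=\Oo_{F_n}[1/2]$ with $r=2^n$. So the right-hand side equals $\sum_{j+k\le m}\dim A(R)_k$, and Proposition \ref{criterion}(i) shows that $(0,C_n,b_n)$ exhausts $R$. \qed

\medskip\noindent
Corollary \ref{thmB} follows, because every finite abelian extension of $K$ unramified outside $2$ is contained in some $F_n$.

\end{document}
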